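\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
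\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}

\begin{document}

\begin{center}
{\LARGE\bf Nilpotent Higgs bundles of arbitrary rank\\[2mm] and holonomy along arbitrary loops}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the holonomy of the real twistor line of a polystable nilpotent Higgs bundle of rank $n$, not fixed by the $\C^\times$-action, grows exponentially in $\zeta^{-\alpha}$. The exponents $\alpha$ that occur are exactly the fractions in $(0,1)$ with denominator at most $n$. For every loop and almost every direction of approach, the trace of the holonomy has an exact exponential rate, given by a period of a secondary spectral curve, unless it vanishes identically. This follows from a WKB theorem for compact Riemann surfaces with no hypothesis on the spectral curve or on the loop.
\end{abstract}

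\tableofcontents

\section{Introduction}

\subsection{Holonomy and the WKB method}

Let $C$ be a compact Riemann surface of genus at least two. A polystable Higgs bundle $(\cE,\phi)$ of rank $n$ and degree zero on $C$ has a harmonic metric $h$, and hence a \emph{real twistor line} of flat connections
\begin{equation}\label{eq:twistor}
\nabla_\zeta=\zeta^{-1}\phi+D_h+\zeta\phi^{\dagger},\qquad \zeta\in\C^\times .
\end{equation}
The WKB method describes the holonomy as $\zeta\to0$ through the eigenvalues of $\phi$. In its usual form it applies to \emph{WKB curves}, along which one eigenvalue has strictly larger real part than the others; see \cite{GMN13} and Mochizuki's appendix to \cite{BDHH21}.

For nilpotent $\phi$ all eigenvalues vanish. Schulz \cite{Sch22} treated this case for stable $\SL(2,\C)$-Higgs bundles that are not $\C^\times$-fixed. He constructed a non-nilpotent \emph{secondary Higgs field} and found a loop $\gamma$ for which $\Tr\Hol_\gamma(\nabla_\zeta)\exp(-Z_\gamma\zeta^{-1/2})$ has a non-zero limit as $\zeta\searrow0$, with $\Re Z_\gamma>0$. In rank $n$ he predicted growth of the form $\exp(Z_\gamma\zeta^{-(m-1)/m})$ along every loop, for an integer $2\le m\le n$. Dimakis and Schulz \cite{DS24} extended the rank two analysis to conformal limit families, in order to prove Simpson's closedness conjecture. Hu \cite{Hu26} has since proved that conjecture in all ranks, using determinant line bundles instead of asymptotics.

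Two difficulties arise in higher rank. The secondary spectral curve may be singular or non-reduced, and there is no general supply of closed WKB curves. The closest results for arbitrary loops that we know are Simpson's. He obtained asymptotic expansions for $d+B+tA$ on a trivial bundle with $A$ diagonal \cite{Sim91}. For a pencil $\nabla+t\phi$ with $(\cE,\phi)$ generic, he continued the Laplace transform of the monodromy and deduced that its upper growth rate is described by a polygon whose vertices are periods \cite{Sim03}. Katzarkov, Noll, Pandit and Simpson \cite{KNPS15} describe limits along ultrafilters by harmonic maps to buildings. Trace asymptotics for specially chosen loops, near a smooth spectral curve, are used in \cite{Tr26}. Formulas for all loops are also known for a different degeneration, along rays of cubic or quartic differentials in Hitchin components \cite{LTW,Ma26}.

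\subsection{WKB families and their periods}

Let $\Delta$ be a small disc with coordinate $s$, let $p\ge1$ be an integer, and put $t=s^{-p}$. A \emph{WKB family} is a holomorphic bundle $\cV$ on $C\times\Delta$ with connections $\nabla_s$ on $\cV|_{C\times\{s\}}$, $s\neq0$, whose flat sections are given in local holomorphic frames by
\[
dy=t\,A(z,s)\,y\,dz,\qquad A\text{ holomorphic}.
\]
Its \emph{leading term} is the Higgs field $\Phi=A(z,0)\,dz$. The twistor line is a WKB family with $s=\zeta$, $p=1$ and leading term $-\phi$; the holomorphic structure of $\cV$ is $\bar\partial_E+\zeta\phi^\dagger+\bar\partial_\zeta$.

Let $\Sigma\subset T^*C$ be the reduced spectral curve of $\Phi$ and $\lambda$ the Liouville form. Let $T\subset C$ be the finite set of \emph{turning points}, over which sheets of $\Sigma$ meet. If there are none, let $T$ be any one point. A \emph{period} is an integral of $\lambda$ over an integral $1$-chain in $\Sigma$ whose boundary lies over $T$. The periods form a countable subgroup $\Gamma(\Phi)\subset\C$.

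\subsection{Main results}

There is a finite set $W\subset\pi_1(C)$, depending only on $n$ and a choice of generators, for which the following holds.

\begin{thm}\label{thm:main}
Let $(\cE,\phi)$ be a polystable Higgs bundle of rank $n$ and degree zero with $\phi^k=0$, not fixed by the $\C^\times$-action. There are a reduced fraction $\alpha=p/q$, with $q\le n$ and $0<\alpha\le1-1/k$, and a non-nilpotent Higgs bundle $(\cE',\Phi)$ with the following properties.
\begin{enumerate}
\item[(i)] There are constants $c_1,c_2>0$ such that for all sufficiently small $\zeta\in\C^\times$,
\[
c_1|\zeta|^{-\alpha}\le\max_{\gamma\in W}\log|\Tr\Hol_\gamma(\nabla_\zeta)|\le c_2|\zeta|^{-\alpha}.
\]
\item[(ii)] Let $\gamma$ be any loop whose trace is not identically zero. There is a piecewise constant function $Z_\gamma:\R/2\pi q\Z\to\Gamma(\Phi)$, with finitely many jumps, such that for almost every $\vartheta$,
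\[
\lim_{\rho\searrow0}\rho^{\alpha}\log\big|\Tr\Hol_\gamma(\nabla_{\rho e^{\ii\vartheta}})\big|=\Re\big(Z_\gamma(\vartheta)e^{-\ii\alpha\vartheta}\big).
\]
\end{enumerate}
In particular, for almost every $\vartheta$ this limit is positive for some $\gamma\in W$.
\end{thm}

By (i), the \emph{exponent} $\alpha$ is an invariant of $(\cE,\phi)$. We determine its possible values.

\begin{thm}\label{thm:exponents}
For every reduced fraction $p/q\in(0,1)$ there is a stable nilpotent $\SL(q,\C)$-Higgs bundle on $C$ with exponent $p/q$. Hence the exponents occurring in Theorem~\ref{thm:main} in rank $n$ are exactly the fractions in $(0,1)$ with denominator at most $n$.
\end{thm}

Thus the prediction $\alpha=(m-1)/m$ fails in general, already for $\SL(3,\C)$, where $\alpha=1/3$ occurs. For large denominators we also obtain an asymptotic equivalence on every ray.

\begin{thm}\label{thm:sharp}
In Theorem~\ref{thm:main}, suppose that $q>n/2$, which is automatic for $n\le3$. For every ray $\arg\zeta=\vartheta$ there are a loop $\gamma$ and constants $Z_1,\dots,Z_p$, with $Z_p\in\Gamma(\Phi)$ and $\Re(Z_pe^{-\ii\alpha\vartheta})>0$, such that
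\[
\Tr\Hol_\gamma(\nabla_\zeta)\cdot\exp\Big(-\sum_{j=1}^pZ_j\zeta^{-j/q}\Big)
\]
has a non-zero limit as $\zeta\to0$ along the ray.
\end{thm}

For $n=2$ this is Schulz's theorem.

\subsection{Generalizations}

Theorem~\ref{thm:main}(ii) is a case of a result about all WKB families. Its proof is the core of the paper.

\begin{thm}\label{thm:general}
Let $\nabla_s$ be any WKB family on $C$. Let $F$ be a polynomial in traces of holonomies of $\nabla_s$ that is not identically zero in $s$. There is a piecewise constant function $Z:\R/2\pi p\Z\to\Gamma(\Phi)$, with finitely many jumps, such that for almost every $\theta$,
\[
\log|F|=\Re\big(Z(\theta)\,t\big)+o(|t|)\qquad\text{as }t\to\infty\text{ with }\arg t=\theta .
\]
\end{thm}

Compared with \cite{Sim03}, there is no genericity assumption, the family need not be a pencil, and the growth rate is a true limit. It follows that on almost every ray the rescaled logarithms of the moduli of all eigenvalues of all holonomies converge, with no need for an ultrafilter (Corollary~\ref{cor:eigen}). Together with Proposition~\ref{prop:secondary}, the theorem also applies to conformal limit families with nilpotent leading term.

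Some directions have to be excluded: a diagonal family can have trace $2\cosh(Zt)$. We do not show that only finitely many directions are exceptional for a given $F$. Outside Theorem~\ref{thm:sharp}, we neither determine the subexponential factor nor say which period occurs.

The idea of the proof is to measure how well parallel transport can be approximated by finite sums of exponentials whose coefficients have subexponential growth on a half-plane. We show that any bound for the error that holds on the whole surface can be strictly improved near each point, including each turning point. By compactness, the error can then be made smaller than any exponential.

\medskip
\noindent\textbf{Structure:} Section~\ref{sec:prelim} collects the analytic tools. In Section~\ref{sec:exponent} we construct $\alpha$ and $\Phi$ and prove Theorem~\ref{thm:main}(i). Section~\ref{sec:loops} proves Theorems~\ref{thm:general} and~\ref{thm:main}(ii), and Section~\ref{sec:cyclic} proves Theorems~\ref{thm:exponents} and~\ref{thm:sharp}. Appendix~\ref{app:stokes} contains an algebraic result on Stokes data that is used at the turning points.

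\section{Asymptotics on a half-plane}\label{sec:prelim}

\subsection{Growth and defect}

Let $I=[-\pi/2,\pi/2]$. A \emph{germ at} $\theta\in I$ is a holomorphic function of exponential type on some set $\{\Re t>R,\ |\arg t-\theta|<\epsilon\}$. Put
\[
\tau_\theta(f)=\inf\{c\in\R: f=O(e^{c|t|})\text{ on some such set}\}.
\]
We call $f$ \emph{small} if $\tau_\theta(f)<0$. The germs that are $O(\exp|t|^\beta)$ for some $\beta<1$ form a sheaf of rings $\cA$ on $I$. Its global sections are functions on half-planes $\Re t>R$.

We use Hayman's theorem (\cite{Hay56}, \cite[Lecture 15]{Lev96}). It says that a positive superharmonic function $v$ on $\Re t>R$ satisfies $v=c\Re t+o(|t|)$, where $c=\inf v/(\Re t-R)$, as $t\to\infty$ outside a union of discs $|t-t_m|<r_m$ with $\sum r_m/|t_m|<\infty$. Almost every ray meets only finitely many of these discs. For $0\ne u\in\cA(I)$, apply this to $v=\mathrm{const}+\Re t^{\beta'}-\log|u|$ with $\beta<\beta'<1$. We get $u=e^{-ct}u_0$, where $u_0\in\cA(I)$ and
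\begin{equation}\label{eq:neutral}
\log|u_0|=o(|t|)\quad\text{along almost every ray.}
\end{equation}

Fix a subgroup $B\subset\R$. Let $\cR$ be the ring of finite sums $r=\sum e^{Z_lt}u_l$ with $\Im Z_l\in B$ and $u_l\in\cA(I)$. Each $r$ has a \emph{normal form}, in which the $\Im Z_l$ are distinct and each $u_l$ satisfies \eqref{eq:neutral}. In all but finitely many directions the numbers $\Re(Z_le^{\ii\theta})$ are distinct. Therefore
\begin{equation}\label{eq:normal}
\lim_{\rho\to\infty}\rho^{-1}\log|r(\rho e^{\ii\theta})|=\max_l\Re(Z_le^{\ii\theta})
\end{equation}
for almost every $\theta$. It follows that $\tau_\theta(r)$ equals the right-hand side for every interior point $\theta$ of $I$.

For interior $\theta$, define the \emph{defect} of a germ by
\[
\nu_\theta(f)=\inf_{r\in\cR}\tau_\theta(f-r).
\]
At the endpoints put $\nu_\theta=\tau_\theta$. For matrices, take the maximum over the entries. Both $\tau_\theta$ and $\nu_\theta$ are upper semicontinuous in $\theta$. Omitting $\theta$, we have $\nu\le\tau$ and
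\begin{equation}\label{eq:leibniz}
\nu(f+g)\le\max\{\nu(f),\nu(g)\},\qquad
\nu(fg)\le\max\{\nu(f)+\tau(g),\ \tau(f)+\nu(g)\}.
\end{equation}
For the second inequality, write $fg-rr'=(f-r)g+r(g-r')$ and note that we may assume $\tau(r)\le\tau(f)$. We use \eqref{eq:leibniz} without further comment. For an invertible matrix $G$ we also have
\begin{equation}\label{eq:inverse}
\tau(G^{\pm1})\le0\ \text{ and }\ \nu(G^{-1})<0\quad\Longrightarrow\quad\nu(G^{-1})\le\nu(G).
\end{equation}
Indeed, choose $r$ over $\cR$ with $G^{-1}-r$ small, and truncate the series $G^{-1}=r\sum_m(1-Gr)^m$.

\subsection{A gluing lemma}

The following lemma is a version of the classical Cauchy--Heine construction. Recovering the structure of a function from its jumps is also the point of view of \cite{KS20}.

\begin{lem}\label{lem:glue}
Let $-\pi/2=\theta_0<\dots<\theta_{m+1}=\pi/2$ and $L>0$. Let $f_a$ be a section of $\cA$ near $[\theta_a,\theta_{a+1}]$ for $0\le a\le m$. Suppose that the jumps $d_a=f_a-f_{a-1}$ satisfy $\nu_{\theta_a}(d_a)\le-L\cos\theta_a$ for $1\le a\le m$. Then $\nu_\theta(f_a)\le-L\cos\theta$ for all $a$ and all $\theta\in[\theta_a,\theta_{a+1}]$.
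\end{lem}

\begin{proof}
Fix $0<L'<L$ and choose $r_a\in\cR$ with $\tau_{\theta_a}(d_a-r_a)<-L'\cos\theta_a$. Then $\tau_\theta(r_a)\le0$ near $\theta_a$. So each term $e^{Zt}u$ of the normal form of $r_a$ has $\Re(Ze^{\ii\theta})\le0$ near $\theta_a$. As $\Re(Ze^{\ii\theta})/\cos\theta$ is monotone in $\theta$, this inequality holds on $[\theta_a,\pi/2]$ or on $[-\pi/2,\theta_a]$. In the first case subtract the term from all $f_b$ with $b\ge a$. In the second case add it to all $f_b$ with $b<a$. This keeps the $f_b$ in $\cA$, and changes neither their defects at interior points nor the other jumps. We may therefore assume that $e^{L't}d_a$ is small at $\theta_a$ for every $a$.

Let $\ell_a$ be the part of the ray $\arg t=\theta_a$ with $\Re t\ge R$, for large $R$, and put
\[
w(t)=\frac{e^{-L't}}{2\pi\ii}\sum_a\int_{\ell_a}\frac{e^{L'\xi}d_a(\xi)}{\xi-t}\,d\xi .
\]
Deforming the rays shows that $w=O(e^{-L'\Re t})$ on $\Re t>R+1$, and that the same holds for its continuation slightly across each ray. The jump of $w$ across $\ell_a$ is $d_a$. So the functions $f_a-w$ glue to an element of $\cA(I)\subset\cR$, and $\nu_\theta(f_a)\le-L'\cos\theta$. Now let $L'\to L$.
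\end{proof}

\subsection{Local splittings}\label{subsec:local}

Consider a WKB family, with $s=t^{-1/p}$ the principal branch. Multiplying $s$ by a constant of modulus one rotates $t$ and $\Phi$ oppositely, so any direction can be placed at the center of $I$.

Choose a connected finite cover $X\to C$, unbranched outside $T$, on which the distinct eigenvalues of $\Phi$ become holomorphic $1$-forms $\mu_1,\dots,\mu_r$. Pull the family back to $X$, and let $T_X$ be the preimage of $T$. For local primitives $\Lambda_i$ of $\mu_i$, write
\[
\Lambda_{ij}=\Lambda_i-\Lambda_j,\qquad f^\theta_{ij}=\Re(e^{\ii\theta}\Lambda_{ij}).
\]

Fix $\theta\in I$ and $x\in T_X$. Take a coordinate $z$ centered at $x$ and normalize $\Lambda_i(x)=0$. For $i\ne j$ we have
\begin{equation}\label{eq:leading}
\Lambda_{ij}=c_{ij}z^{a_{ij}}(1+O(z)),\qquad c_{ij}\ne0,\quad a_{ij}\ge1 .
\end{equation}
Put $\sigma=\log z$. Given a direction $\psi$, choose $\kappa\notin\R$ with $\Re(c_{ij}e^{\ii(\theta+a_{ij}\psi)}\kappa)\neq0$ for all $i\ne j$, and consider the sector
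\[
\Omega=\{x\}\cup\{\sigma=\sigma_0+\ii\psi+u+v\kappa:\ u\le0,\ |v|\le\epsilon\}.
\]
The zeros of $\psi'\mapsto\Re(c_{ij}e^{\ii(\theta+a_{ij}\psi')})$ are isolated. So if $\epsilon>0$ is small, and then $\sigma_0\ll0$, the following holds for all $i\ne j$.
\begin{itemize}
\item[(M)] The $v$-derivative of $f^\theta_{ij}$ on $\Omega$, and its $u$-derivative on the sides $v=\pm\epsilon$, have modulus at least $c|z|^{a_{ij}}$, for some $c>0$.
\end{itemize}
At $x\notin T_X$ we put $\sigma=z$ and $\Omega=\{u+v\kappa:|u|,|v|\le\epsilon\}$. For suitable $z$, $\kappa$ and $\epsilon$, property (M) holds with lower bound $c$.

We call sets of either kind \emph{model domains at} $\theta$. They can be taken arbitrarily small, and they remain model domains for nearby $\theta$. For each $i\ne j$ there is a vertex of $\Omega$, possibly the tip $x$, to which every point of $\Omega$ is joined by a path on which $f^\theta_{ij}$ increases. The path runs in the $v$-direction to one side, and then along that side.

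\begin{lem}\label{lem:local}
For all $\theta$ and $x$, and all $\psi$ if $x\in T_X$, there is a model domain $\Omega$ with the following property. For large $t$ with $\arg t$ near $\theta$, there is a flat frame $G(y,t)e^{t\Lambda(y)}$ on $\Omega$, holomorphic in $t$, with $\|G^{\pm1}\|\le\exp|t|^\beta$ uniformly on $\Omega$, for some $\beta<1$. Here $\Lambda$ is block diagonal with scalar blocks $\Lambda_i$.
\end{lem}

\begin{proof}
This is the usual block diagonalization, cf.\ \cite{Was65}. We treat $x\in T_X$. The other case is the same, with a holomorphic initial frame and no truncation of the domain.

Choose a meromorphic frame in which $\Phi$ is block diagonal, with blocks $\mu_i$ plus a strictly upper triangular matrix. Conjugate by $\diag(t^{-\delta},\dots,t^{-n\delta})$, where $0<n\delta<1/p$. With $'=d/d\sigma$, the system becomes $y'=(t\Lambda'+E)y$, where $\|E\|=O(|t|^{\beta_0}|z|^{-N})$ for some $\beta_0<1$ and $N$.

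Let $a=\max a_{ij}$ and choose $b>0$ with $\beta_0+bN<1-ba$. Start with a model domain and replace it by the parallelogram
\[
\Omega_t=\{\sigma_0+\ii\psi+v\kappa-ub(\log t-\ii\theta):\ 0\le u\le1,\ |v|\le\epsilon\}.
\]
On $\Omega_t$ we have $\|E\|=O(|t|^{\beta_0+bN})$. For $\arg t$ close to $\theta$, property (M) persists on $\Omega_t$. So every point is joined to a vertex $\sigma_{ij}(t)$, which is holomorphic in $t$, by a path on which $\Re(t\Lambda_{ij})$ increases at rate at least $c|t|^{1-ba}$.

Substitute $y=(1+\Xi)w$, with $\Xi$ block off-diagonal, and let $D$ be the block diagonal part of $E(1+\Xi)$. We obtain $w'=(t\Lambda'+D)w$ provided that
\[
\Xi_{ij}(\sigma)=\int_{\sigma_{ij}(t)}^{\sigma}e^{t(\Lambda_{ij}(\sigma)-\Lambda_{ij}(\tilde\sigma))}\big(E(1+\Xi)-\Xi D\big)_{ij}(\tilde\sigma)\,d\tilde\sigma\qquad(i\ne j).
\]
Along the above paths the integral operator has norm $O(|t|^{ba-1})$. For large $t$ the right-hand side is thus a contraction of the ball $\sup\|\Xi\|\le1/2$. Its iterates are holomorphic in $(\sigma,t)$, and hence so is its fixed point.

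Let $H$ solve $H'=DH$, with $H=1$ at a fixed interior point. Then $w=He^{t\Lambda}$ is a solution, and $\log\|H^{\pm1}\|=O(|t|^{\beta_0+bN}\log|t|)$. The initial changes of frame and their inverses are polynomially bounded in $t$. This proves the estimate on $\Omega_t$. On the disc $|z|=O(|t|^{-b})$, both $e^{\pm t\Lambda}$ and the parallel transport in a holomorphic frame are $\exp O(|t|^{1-b})$. So the estimate holds on a smaller model domain, including its tip.
\end{proof}

\section{The growth exponent}\label{sec:exponent}

\subsection{A secondary Higgs field in arbitrary rank}

We replace the explicit gauge transformation of \cite{Sch22} by the cyclic vector argument that computes the slope of an irregular singularity \cite[II.1]{Del70}.

\begin{prop}\label{prop:secondary}
Let $\nabla_\zeta$ be a WKB family of rank $n$ with $t=\zeta^{-1}$. Then one of the following holds.
\begin{enumerate}
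\item[(a)] All traces of holonomies extend holomorphically to $\zeta=0$.
\item[(b)] There are coprime $p,q\ge1$ with $q\le n$ such that $\nabla_{s^q}$ is isomorphic, for small $s\ne0$, to a WKB family with $t=s^{-p}$ and non-nilpotent leading term $\Phi$. The coefficient of $\mu^{n-j}$ in $\det(\mu-\Phi)$ vanishes unless $q$ divides $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbb K$ be the field of germs of meromorphic functions along $C\times\{0\}$, and let $\ord$ be the order of vanishing along this curve. The germs of meromorphic sections of $\cV$ form an $n$-dimensional $\mathbb K$-vector space. Indeed, after twisting by a line bundle of large degree on $C$, sections over $C\times\{0\}$ extend to a neighborhood.

Let $\xi\ne0$ be a meromorphic vector field on $C$, and write $\partial$ for the covariant derivative along $\xi$. Note that $\ord(\xi f)\ge\ord f$. By the cyclic vector lemma \cite[II.1.3]{Del70} there is a basis $v,\partial v,\dots,\partial^{n-1}v$. Write $\partial^nv=\sum_{j=1}^nb_j\partial^{n-j}v$, and let
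\[
p/q=\max\{0,\ -\ord(b_1)/1,\ \dots,\ -\ord(b_n)/n\}
\]
in lowest terms. Substitute $\zeta=s^q$ and put $e_j=(s^p\partial)^jv$ for $0\le j<n$. In this basis $s^p\partial$ has a companion matrix with coefficients $s^{pj}b_j$. Their orders in $s$ are $pj+q\ord b_j\ge0$. Equality is possible only if $q\mid j$, and it holds for some $j$ if $p>0$.

Let $\cV'$ be the sheaf of meromorphic sections that are holomorphic sections of $\cV$ off $s=0$, and whose coordinates in the basis $e_j$ have no pole along $s=0$. Near $s=0$ we have $\cV'=s^{-N}\cV\cap\bigoplus\mathcal O(D)e_j$, for large $N$ and a sufficiently large divisor $D$ not containing $\{s=0\}$. So $\cV'$ is coherent and reflexive. On a smooth surface it is therefore locally free.

By construction $s^p\nabla$ preserves $\cV'$. If $p=0$, this gives (a). If $p>0$, it gives (b), since the leading term is generically given, up to sign, by the companion matrix at $s=0$.
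\end{proof}

\subsection{A lower bound without WKB curves}

Fix a finite generating set of $\pi_1(C)$ that is closed under inverses. The conjugation invariants of a tuple $M=(M_j)$ of $n\times n$ matrices are generated by the traces of finitely many words \cite{Pro76}. Let $W$ be the set of these words, evaluated on the generators. Then
\begin{equation}\label{eq:git}
\inf_g\|gMg^{-1}\|\le\mathrm{const}\cdot\max_{w\in W}|\Tr w(M)|^{1/|w|}.
\end{equation}
To see this, replace $M$ by a point of least norm in its orbit closure. Both sides are homogeneous of degree one. The points of norm one that have least norm in their orbit closures form a compact set. The invariants of positive degree have no common zero on this set, since these orbit closures do not contain $0$.

\begin{prop}\label{prop:lower}
For a WKB family with non-nilpotent leading term, there are $c_1,c_2>0$ such that $c_1|t|\le\max_{\gamma\in W}\log|\Tr\Hol_\gamma(\nabla_s)|\le c_2|t|$ for all small $s\neq0$.
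\end{prop}

The proof uses a scalar counterpart of the harmonic maps of \cite{KNPS15}.

\begin{proof}
The upper bound is Gr\"onwall's inequality. If the lower bound fails, the maximum is at most $o(|t|)$ along some sequence $s\to0$. We pass to subsequences freely and may assume that $\arg s\to0$. By \eqref{eq:git} there are flat frames $\Psi$ on the universal cover of $C$ in which the monodromy of each generator has norm at most $e^{o(|t|)}$.

Fix a hermitian metric on $\cV$ and a point $z_0$ not over $T$. For $1\le d\le n$ put
\[
u_d(z)=|t|^{-1}\big(\log\|{\wedge^d}\Psi(z)\|-\log\|{\wedge^d}\Psi(z_0)\|\big).
\]
These functions are uniformly Lipschitz, and they are invariant under each deck transformation up to $o(1)$. Their Laplacians are bounded below by $-O(|t|^{-1})$, because $\wedge^d\Psi$ is a holomorphic section of a bundle with bounded curvature. Every limit is therefore a subharmonic function on $C$, hence constant. So $u_d\to0$ locally uniformly.

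By Lemma~\ref{lem:local}, near $z_0$ we have $\Psi=Ge^{t\Lambda}S$, with $\Lambda(z_0)=0$ and $S$ independent of $z$. Order the rows of $S$ so that each is as far as possible from the span of the previous ones. Gram--Schmidt then writes $S$ as a product of three matrices: a unipotent one with entries of modulus at most one, a diagonal one with decreasing positive entries, and a unitary one. So for every $d$ the wedge of the first $d$ rows has norm comparable to $\|{\wedge^d}S\|$.

Let the rows, in this order, lie in the blocks $i_1,\dots,i_n$. We may assume that these are independent of $s$. Then
\[
u_d(z)\ge\Re(\Lambda_{i_1}+\dots+\Lambda_{i_d})(z)-o(1).
\]
The harmonic function on the right thus has a local maximum at $z_0$, and so $\mu_{i_1}+\dots+\mu_{i_d}=0$. As this holds for all $d$, every eigenvalue of $\Phi$ vanishes. This is a contradiction.
\end{proof}

\subsection{The exponent of a twistor line}

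\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We first exclude case (a) of Proposition~\ref{prop:secondary}, by a Liouville argument like that of \cite{DS24}. The connection $\nabla_{-1/\bar\zeta}$ is the $h$-dual of $\nabla_\zeta$, so
\[
\Tr\Hol_\gamma(\nabla_{-1/\bar\zeta})=\overline{\Tr\Hol_{\gamma^{-1}}(\nabla_\zeta)}.
\]
In case (a) all traces are therefore bounded on $\C^\times$, and hence constant. For $|\zeta|=1$, the connection $\nabla_\zeta$ is the semisimple connection that corresponds to $(\cE,\zeta^{-1}\phi)$. Semisimple connections are determined by their traces, so all these Higgs bundles are isomorphic. By \cite[Lemma 4.1]{Sim92}, $(\cE,\phi)$ is then a $\C^\times$-fixed point, contrary to assumption.

So case (b) holds. It defines $\alpha=p/q$ and $(\cE',\Phi)$, with $t=\zeta^{-\alpha}$. Proposition~\ref{prop:lower} gives (i).

To bound $\alpha$, split the filtration by the subbundles $\ker\phi^j$ orthogonally as $V_1\oplus\dots\oplus V_k$. Conjugate by the automorphism that equals $|\zeta|^{j/k}$ on $V_j$. This multiplies a component $V_j\to V_i$ by $|\zeta|^{(j-i)/k}$, and $\phi$ only has components with $i<j$. All terms of \eqref{eq:twistor} become $O(|\zeta|^{-1+1/k})$. The lower bound in (i) now gives $\alpha\le1-1/k$.
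\end{proof}

\section{WKB analysis along arbitrary loops}\label{sec:loops}

\subsection{The inductive statement}

We keep the notation of Section~\ref{subsec:local}. Choose a countable dense subset of $C$ that contains $T$, and let $Y\subset X$ be its preimage. Let $\Gamma_Y$ be the countable group of integrals of $\lambda$ over chains in $\Sigma$ with boundary over this subset. We define $\cR$ and $\nu$ using $B=\Im\Gamma_Y$. Thus $e^{t(\Lambda_i(y)-\Lambda_i(y'))}\in\cR$ for $y,y'\in Y$. The set $Y$ serves only to identify the growth rates as periods.

Let $P(c)$ denote parallel transport along a path $c$ in $X$. Inside a small disc we write $P(y,y')$ for the transport from $y'$ to $y$. We take matrices in frames that are holomorphic at $s=0$; the choice does not affect $\tau$ or $\nu$. Fix a metric on $X$ so large that $|\mu_i|\le1$ and $\tau_\theta(P(c))\le\ell(c)$, the length of $c$. For $M\ge0$ consider the statement
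\begin{itemize}
\item[$\mathrm H(M)$:] $\nu_\theta(P(c))\le-M\cos\theta+\ell(c)$ for all $\theta\in I$ and all paths $c$ with endpoints in $Y$.
\end{itemize}
The statement $\mathrm H(0)$ holds trivially. We will prove $\mathrm H(M)$ for all $M$.

A \emph{decomposition} over a commutative ring is a tuple $\Pi=(\Pi_1,\dots,\Pi_r)$ of $n\times n$ matrices with $\Pi_i\Pi_j=\delta_{ij}\Pi_i$ and $\sum\Pi_i=1$.

\begin{deff}
A \emph{chart} consists of a relatively open interval $J\subset I$, a set $\Omega$ that is a model domain at every $\theta\in J$, and decompositions $\Pi(y)$ over $\cA(J)$ that are parallel in $y\in\Omega$. We require that
\[
K_i(y,y')=e^{-t(\Lambda_i(y)-\Lambda_i(y'))}P(y,y')\Pi_i(y')
\]
have entries in $\cA(J)$ for all $y,y'\in\Omega$.

An \emph{atlas at} $x\notin T_X$ is a finite set of charts centered at $x$ whose intervals cover $I$. An \emph{atlas at} $x\in T_X$ is a finite set of charts with tip $x$, each equipped with an open arc $V$ whose closure lies in the interior of the arc of directions of $\Omega$, such that the sets $J\times V$ cover $I\times S^1$.
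\end{deff}

Atlases exist by Lemma~\ref{lem:local}. In a chart we have
\begin{equation}\label{eq:PK}
P(y,y')=\sum_ie^{t(\Lambda_i(y)-\Lambda_i(y'))}K_i(y,y'),\qquad K_i(y,y'')=K_i(y,y')K_i(y',y'').
\end{equation}
For two charts whose domains both contain $y$ and $y'$, we have
\begin{equation}\label{eq:compare}
\Pi_i(y)\Pi'_j(y)=e^{t(\Lambda_{ij}(y)-\Lambda_{ij}(y'))}K_i(y,y')K'_j(y',y).
\end{equation}
The \emph{defect of a chart} at $\theta$ is the supremum of $\nu_\theta(K_i(y,y'))$ over all $i$ and all $y,y'\in\Omega\cap Y$.

\subsection{From transport to charts}

\begin{lem}\label{lem:newton}
Assume $\mathrm H(M)$ with $M>0$. Suppose that a chart with domain $\Omega$ has negative defect at an interior point $\theta$ of $I$. For every $\epsilon>0$ there is a chart with the same domain, on an interval around $\theta$, whose defect at each $\theta'$ of that interval is at most $-M\cos\theta'+\epsilon$.
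\end{lem}

\begin{proof}
We work with germs at $\theta$. Fix $y_0\in\Omega\cap Y$ and normalize $\Lambda_i(y_0)=0$.

\emph{A reference decomposition.} Choose a matrix $S$ over $\cR$ such that $S-\sum_j j\,\Pi_j(y_0)$ is small. Let $\Pi^0_j$ be the spectral projector of $S$ for the disc of radius $1/2$ around $j$. By the resolvent formula, $\Pi_j^0-\Pi_j(y_0)$ is small. The matrix $Q=\prod_j(S-j)$ is small as well. By Hermite interpolation, for every $m$ the projector $\Pi^0_j$ is a polynomial in $S$ plus $Q^m$ times a matrix over $\cA$. So $\nu(\Pi^0_j)=-\infty$.

From now on blocks are taken with respect to $\Pi^0$, and $\Lambda=\sum\Lambda_i\Pi_i^0$. Put $G(y)=\sum_iK_i(y,y_0)\Pi^0_i$. Then $G(y_0)-1$ is small, $G(y)^{-1}=G(y_0)^{-1}\sum_iK_i(y_0,y)$, and
\begin{equation}\label{eq:frame}
P(y,y')=G(y)\,e^{t(\Lambda(y)-\Lambda(y'))}\,G(y')^{-1}.
\end{equation}
Moreover, there is $N>0$ such that
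\begin{equation}\label{eq:N}
\nu(G(y)^{\pm1})\le-N\qquad\text{for all }y\in\Omega\cap Y.
\end{equation}
Conversely, any solution of \eqref{eq:frame} with all $G(y)^{\pm1}$ over $\cA$ on a common interval gives a chart, with $K_i(y,y')=G(y)\Pi^0_iG(y')^{-1}$.

\emph{The Newton step.} Let $N_1=\min\{M\cos\theta,2N\}$ and let $\rho>0$ be small. We modify $G$ so that \eqref{eq:N} holds with $N_1-O(\rho)$ in place of $N$. The implied constants are absolute.

For $y\in\Omega\cap Y$ choose $R(y)$ over $\cR$ with $R(y)G(y)=1+E(y)$ and $\tau(E(y))\le-N+\rho$. By \eqref{eq:inverse}, $\nu(R(y)^{-1})=-\infty$. If $y,y'\in\Omega\cap Y$ are within distance $\rho$, then $\mathrm H(M)$ shows that
\[
R(y)P(y,y')R(y')^{-1}=(1+E(y))\,e^{t(\Lambda(y)-\Lambda(y'))}\,(1+E(y'))^{-1}
\]
has defect at most $-M\cos\theta+\rho$. Expand the right-hand side to first order in $E$ and take the $(i,j)$ block. With $\hat E_{ij}(y)=e^{-t\Lambda_{ij}(y)}E_{ij}(y)$, this gives
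\begin{equation}\label{eq:chain}
\nu\big(\hat E_{ij}(y)-\hat E_{ij}(y')\big)\le-N_1-f^\theta_{ij}(y)+O(\rho).
\end{equation}

For $i\ne j$ choose $y_{ij}\in\Omega\cap Y$ within $\rho$ of the vertex where $f^\theta_{ij}$ is largest, and let $y_{ii}=y_0$. Any $y\in\Omega\cap Y$ is joined to $y_{ij}$ by a finite chain in $\Omega\cap Y$, with steps at most $\rho$, on which $f^\theta_{ij}\ge f^\theta_{ij}(y)-O(\rho)$. The defect of a sum is at most the largest defect of a summand. Hence \eqref{eq:chain} also holds with $y'=y_{ij}$.

Define $D_{ij}(y)=e^{t\Lambda_{ij}(y)}\hat E_{ij}(y_{ij})$. Then $\tau(D(y))\le-N+O(\rho)$, uniformly on $\Omega$, and $\nu(E(y)-D(y))\le-N_1+O(\rho)$ on $\Omega\cap Y$. The matrix $e^{-t\Lambda}De^{t\Lambda}$ is independent of $y$, so $G'=G(1-D)$ again satisfies \eqref{eq:frame}. Finally,
\[
G'=R^{-1}\big(1+(E-D)-ED\big)
\]
has defect at most $-N_1+O(\rho)$. By \eqref{eq:inverse}, so has its inverse.

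\emph{Conclusion.} After finitely many steps we have a chart whose defect at $\theta$ is less than $-M\cos\theta+\epsilon/2$. For $y,y'$ in a finite $\rho$-net of $\Omega\cap Y$, semicontinuity gives $\nu_{\theta'}(K_i(y,y'))\le-M\cos\theta'+\epsilon/2$ on an interval around $\theta$. By $\mathrm H(M)$ this extends to all of $\Omega\cap Y$, with a loss $O(\rho)$.
\end{proof}

\subsection{The local gain}

\begin{prop}\label{prop:gain}
Assume $\mathrm H(M)$ and let $x\in X$. There are $L>M$ and an atlas at $x$ whose charts have defect at most $-L\cos\theta$ at every $\theta$ of their intervals.
\end{prop}

\begin{proof}
The argument is run first for $M=0$, starting from any atlas at $x$. For $M>0$ we start from the atlas produced for $M=0$, whose charts have negative defect at interior points. Normalize $\Lambda_i(x)=0$.

\emph{Step 1: the size of the gain.} For $x\in T_X$ and $\omega=(\theta,\psi)\in I\times S^1$, use \eqref{eq:leading} to define
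\begin{equation}\label{eq:order}
i\prec_\omega j\quad\Longleftrightarrow\quad i\ne j\ \text{ and }\ \Re\big(c_{ij}e^{\ii(\theta+a_{ij}\psi)}\big)<0 .
\end{equation}
There is $\eta>0$, depending only on the domains and arcs of the atlas, such that the following holds for all $\theta\in I$, all $i\ne j$ and any two charts.
\begin{itemize}
\item If $x\notin T_X$, some $y'\in\Omega\cap\Omega'\cap Y$ has $f^\theta_{ij}(y')>2\eta$.
\item If $x\in T_X$, the same holds whenever $i\not\prec_{(\theta,\psi)}j$ for some $\psi\in V\cap V'$.
\end{itemize}
The first assertion holds because $\Lambda_{ij}$ is an open map. For the second, $\Omega\cap\Omega'$ contains a sector of fixed radius and opening around $\psi$. In some direction of this sector the real part in \eqref{eq:order} exceeds a fixed positive constant. Take $y'$ near that direction, at a small fixed radius.

Put $m(\theta)=\max\{M\cos\theta-\eta/2,\,0\}$. Define subsheaves of $\cA$ by imposing, at every $\theta$, the conditions
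\[
\cF:\ \nu_\theta(f)\le-m(\theta);\qquad\qquad
\cJ:\ \tau_\theta(f)\le-\eta\ \text{ and }\ \nu_\theta(f)\le-m(\theta)-\eta .
\]
Then $\cF$ is a sheaf of rings and $\cJ$ is an ideal in it. Sections of $\cJ$ satisfy
\begin{equation}\label{eq:J}
\nu_\theta(f)\le-M\cos\theta-\eta/2 .
\end{equation}

We may assume that all $K_i(y,y')$ with $y,y'\in Y$ have entries in $\cF$, without changing the domains, the arcs or $\eta$. This is automatic where $m=0$, in particular for $M=0$ and near the endpoints of $I$. Elsewhere it follows from Lemma~\ref{lem:newton} and compactness. We will prove the proposition with $L=M+\eta/4$.

\emph{Step 2: ordinary points.} Let $x\notin T_X$, and let $y,y'\in Y$ lie in all the domains and within $\eta/20$ of $x$. By \eqref{eq:compare} and Step 1, $\Pi_i(y')\Pi_j'(y')$ has entries in $\cJ$ for $i\ne j$. Hence so has $\Pi_i(y')-\Pi'_i(y')$. By \eqref{eq:PK},
\[
K_i(y,y')-K'_i(y,y')=\sum_je^{t(\Lambda_{ji}(y)-\Lambda_{ji}(y'))}K_j(y,y')\big(\Pi_i(y')-\Pi_i'(y')\big).
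\]
The exponentials have $\tau\le\eta/5$. By \eqref{eq:J}, the difference has defect at most $-L\cos\theta$. Lemma~\ref{lem:glue} gives the same bound for $K_i(y,y')$ in each chart. Shrinking the domains completes this case.

\emph{Step 3: new charts at a turning point.} Let $x\in T_X$, and write $\Pi$ for $\Pi(x)$. Put $\cQ=\cF/\cJ$. If $\omega$ lies in the rectangles $J\times V$ of two charts, then \eqref{eq:compare} and Step 1 give
\begin{equation}\label{eq:compat}
\Pi_i\Pi'_j\equiv\Pi'_i\Pi_j\equiv0\mod\cJ_\theta\qquad\text{unless }i=j\text{ or }i\prec_\omega j .
\end{equation}
So the atlas defines a Stokes datum over $\cQ$, in the sense of Appendix~\ref{app:stokes}.

Fix $\omega$ and a chart around it. By Proposition~\ref{prop:stokes} there is a matrix $u=1+\sum_{i\prec_\omega j}\Pi_iw\Pi_j$ over $\cQ_\theta$ such that the entries of $u\Pi u^{-1}$ extend to global sections of $\cQ$. Lift $w$ to $\cF_\theta$. Then $u$ is unipotent over $\cF_\theta$, and $\tilde\Pi=u\Pi u^{-1}$ is a decomposition over $\cF_\theta$.

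On a sufficiently small interval and model domain around $\omega$ we have $\Re(t\Lambda_{ij})\le0$ for all $i\prec_\omega j$. There $\tilde\Pi$ defines a chart, because
\[
\tilde K_j(y,x)=\sum_{i\preceq_\omega j}e^{t\Lambda_{ij}(y)}K_i(y,x)\tilde\Pi_j,\qquad
\tilde K_i(x,y)=\sum_{j\succeq_\omega i}e^{t\Lambda_{ij}(y)}\tilde\Pi_iK_j(x,y).
\]
Choose an atlas of these new charts, each defined and representing the Stokes datum on a neighborhood of $\bar J\times\bar V$, and drop the tildes. Then \eqref{eq:compat} holds on the closed rectangles. In addition, each $\Pi$ now extends modulo $\cJ$ to all of $I$.

A global section of $\cQ$ is represented by sections of $\cF$ on a subdivision of $I$, with jumps in $\cJ$. So \eqref{eq:J} and Lemma~\ref{lem:glue} show that
\begin{equation}\label{eq:lifts}
\nu_\theta(f)\le-L\cos\theta\quad\text{for every local lift $f\in\cF_\theta$ of a global section of }\cQ .
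\end{equation}

\emph{Step 4: points near a turning point.} Take two charts and $i\ne j$, and put $S_{ij}=e^{t\Lambda_{ij}(y)}\Pi_i\Pi'_j$. We claim that for all $y\in Y\setminus\{x\}$ sufficiently close to $x$,
\begin{equation}\label{eq:S}
\tau_\theta(S_{ij})<0\quad\text{and}\quad\nu_\theta(S_{ij})\le-L\cos\theta
\end{equation}
whenever $(\theta,\arg z(y))$ lies in both rectangles. If $\Pi_i\Pi'_j\equiv0$ modulo $\cJ_\theta$, this follows from \eqref{eq:J} as soon as $|\Lambda_{ij}(y)|\le\eta/4$. The remaining points of the closed overlap form a compact set, on which $i\prec j$. On this set $f^\theta_{ij}(y)<0$ for $y$ close to $x$, and \eqref{eq:S} follows from \eqref{eq:lifts}.

Fix such a $y$ and abbreviate $K_j=K_j(y,x)$. Two charts are related by
\begin{equation}\label{eq:jump}
K'_j=K_j\Pi'_j+\sum_{i\ne j}K_iS_{ij}.
\end{equation}
Subdivide $I$ into closed intervals $I_b$, and choose charts $\Pi^b$ whose rectangles contain $I_b\times\{\arg z(y)\}$. Any given chart can be used around any given $\theta$ for which its rectangle contains $(\theta,\arg z(y))$. After refining the subdivision, the global extension of each $\Pi^b$ has a lift $\Pi^{b,c}$ to $\cF$ near each $I_c$, with $\Pi^{b,b}=\Pi^b$. For fixed $a$ and $j$, define near $I_c$
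\[
F_c=\begin{cases}
K_j^c\,\Pi_j^{c-1,c}\,\Pi_j^{c-2,c}\cdots\Pi_j^{a,c},&c>a,\\
K_j^a,&c=a,\\
K_j^c\,\Pi_j^{c+1,c}\,\Pi_j^{c+2,c}\cdots\Pi_j^{a,c},&c<a.
\end{cases}
\]
At each junction, use \eqref{eq:jump} to express the $K_j$ on the side nearer to $I_a$ through the $K_i$ on the other side. Since $\Pi^{b,c}\equiv\Pi^{b,c+1}$ modulo $\cJ$, the jump of $F$ has the form $\sum_iK_i^cS_i'$, where each $S'_i$ satisfies \eqref{eq:S} at the junction. Choose $\delta>0$ such that $\tau(S'_i)\le-\delta$ for the finitely many matrices that arise, for all $a$ and $j$.

Suppose that $\nu_\theta(K^c_i)\le-N\cos\theta$ for all $i$, $c$ and $\theta\in I_c$. This is true for $N=0$. Then the jumps of $F$ have defect at most $-\min\{N+\delta,L\}\cos\theta$. By Lemma~\ref{lem:glue}, the same bound holds for $F_a=K^a_j$. As $a$ and $j$ are arbitrary, we may replace $N$ by $\min\{N+\delta,L\}$. After finitely many steps we reach $N=L$.

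The same argument, with the order of all factors reversed, applies to $K_j(x,y)$. For $y=x$ the bound is \eqref{eq:lifts}. Since $K_j(y,y')=K_j(y,x)K_j(x,y')$, restricting to smaller model domains gives the required atlas.
\end{proof}

\subsection{Growth rates and periods}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{The defect is $-\infty$.} Assume $\mathrm H(M)$. For each $x\in X$, Proposition~\ref{prop:gain} gives an atlas and a neighborhood of $x$ that, for every $\theta$, is covered by the charts with $\theta\in J$. Finitely many of these neighborhoods cover $X$. Let $L>M$ be the least of their constants.

Fix $\theta$ and a path with endpoints in $Y$. With an arbitrarily small increase in length, it is homotopic to a concatenation of paths with endpoints in $Y$, each contained in one chart with $\theta\in J$. By \eqref{eq:PK} each piece $c$ has $\nu_\theta(P(c))\le-L\cos\theta+\ell(c)$. By \eqref{eq:leibniz} the same bound holds for the concatenation. This proves $\mathrm H(L)$.

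The set of $M$ for which $\mathrm H(M)$ holds is a closed interval containing $0$. We have shown that it has no largest element, so it is $[0,\infty)$. Thus $\nu_\theta(P(c))=-\infty$ for all interior $\theta$. Loops in $C$ based at a point of $T$ lift to paths with endpoints in $Y$. Hence $\nu_\theta(F)=-\infty$.

\emph{Existence of the limit.} The function $F$ is holomorphic on a punctured disc in $s$ and has exponential type in $t$. If $\tau_\theta(F)=-\infty$ in one direction, the Phragm\'en--Lindel\"of principle gives the same in all directions, and then $F\equiv0$. So $\tau_\theta(F)$ is finite, and we can choose $r\in\cR$ with $\tau_\theta(F-r)<\tau_\theta(F)=\tau_\theta(r)$.

Let $Z_l$ be the exponents in the normal form of $r$. By \eqref{eq:normal}, for $\theta'$ near $\theta$ we have $\tau_{\theta'}(F)=\max_l\Re(Z_le^{\ii\theta'})$. For almost every such $\theta'$, this number is the limit of $|t|^{-1}\log|F|$ along the ray. Every direction can be placed in the interior of $I$. By compactness of $\R/2\pi p\Z$, we get $\tau_\theta(F)=\Re(Z(\theta)e^{\ii\theta})$ for a piecewise constant $Z$ with finitely many jumps, and the limit exists almost everywhere.

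\emph{The rates are periods.} Let $Z$ be the value on one arc. It is determined by $F$, and so does not depend on $Y$. If we center the half-plane at any $\theta_0$ in this arc, the above argument gives $\Im(e^{\ii\theta_0}Z)\in\Im(e^{\ii\theta_0}\Gamma_Y)$. As $\Gamma_Y$ is countable, one of its elements serves for infinitely many $\theta_0$. Therefore $Z\in\Gamma_Y$.

Suppose that $Z\notin\Gamma(\Phi)$. We get a contradiction by constructing a dense set with $Z\notin\Gamma_Y$, adding one point at a time to $T$. Adding a point of a small disc in $C\setminus T$ enlarges the current group by $\sum_i\Z\Lambda_i(y)$. Here $y$ lies in a fixed lift of the disc, and the $\Lambda_i(y)$ are the integrals of the $\mu_i$ along a common path from a point of $T_X$ to $y$. Each integer combination of the $\Lambda_i$ is either identically zero or non-constant in $y$. So all but countably many points of the disc keep $Z$ outside the group. Letting the discs run through a countable base gives the required set.
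\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Apply Theorem~\ref{thm:general} to the family of Proposition~\ref{prop:secondary}(b), for which $t=\zeta^{-\alpha}$.
\end{proof}

\begin{cor}\label{cor:eigen}
For a WKB family, let $\chi_1(\gamma)\ge\dots\ge\chi_n(\gamma)$ be the logarithms of the moduli of the eigenvalues of $\Hol_\gamma(\nabla_s)$. On almost every ray, $|t|^{-1}\chi_j(\gamma)$ converges for all $j$ and all $\gamma\in\pi_1(C)$. If $\Phi$ is not nilpotent, the limits are not all zero.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:general} to the countably many functions $\Tr\wedge^d\Hol_\gamma$. For $d=0$ and $d=n$ they vanish nowhere. The sum $\chi_1+\dots+\chi_d$ differs by a bounded amount from the least concave majorant of $d\mapsto\log|\Tr\wedge^d\Hol_\gamma|$, by the usual Newton polygon estimate for the roots of a polynomial. This gives convergence. The last assertion follows from Proposition~\ref{prop:lower}.
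\end{proof}

\section{The cyclic case}\label{sec:cyclic}

\subsection{Every exponent occurs}

We use a cyclic Toda system with mixed signs. For $(p,q)=(1,3)$, a system of this kind describes the minimal Lagrangian surfaces in the complex hyperbolic plane studied by Loftin and McIntosh \cite{LM13}.

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
Index by $j\in\Z/q$ and choose a square root of the canonical bundle $K_C$. Let $L_j=K_C^{p/2-j}$ for $0\le j\le p$ and $L_j=\mathcal O_C$ for $p<j<q$. We choose holomorphic maps $a_j:L_j\to L_{j+1}\otimes K_C$. For $j<p$ take $a_j=1$. For $p\le j<q$ take any non-zero map. Such maps exist because each $L_j^{-1}L_{j+1}K_C$ is a power $K_C^d$ with $d\ge1$.

Give $L_0\oplus\dots\oplus L_p$ the diagonal harmonic metric of the uniformizing Higgs bundle, and give the other $L_j$ the flat metric. Fix an area form on $C$ and normalize $\int_C|a_j|^2=1$ for $j\ge p$.

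Now multiply the metric of $L_j$ by $e^{u_j}$, where $\sum u_j=0$, and let $D_0$ be the resulting Chern connection. For $\delta>0$ put
\[
\phi=\sum_{j<p}a_j,\qquad A=\sqrt\delta\sum_{j\ge p}a_j,\qquad
\nabla_\zeta=\zeta^{-1}\phi+(D_0+A-A^\dagger)+\zeta\phi^\dagger .
\]
We have $a_ja_l^\dagger=a_l^\dagger a_j=0$ for $j\ne l$. So the curvature of $\nabla_\zeta$ is $F_{D_0}+[\phi,\phi^\dagger]-[A,A^\dagger]$. With suitable normalizations, it vanishes if and only if
\[
\mathcal T_j(u,\delta):=\Delta u_j-k_j+\delta_je_j-\delta_{j-1}e_{j-1}=0\quad\text{for all }j,\qquad e_j=|a_j|^2e^{u_{j+1}-u_j}.
\]
Here $\Delta$ is the non-positive Laplacian, $k_j$ is the initial curvature of $L_j$, and $\delta_j$ equals $1$ for $j<p$ and $-\delta$ for $j\ge p$. We regard $\mathcal T$ as a map $C^{2,1/2}\to C^{0,1/2}$ between spaces of tuples with sum zero.

We have $\mathcal T(0,0)=0$. The linearization in $u$ at this point is elliptic and self-adjoint, with quadratic form
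\[
-\sum_j\int_C|dv_j|^2-\sum_{j<p}\int_C|a_j|^2(v_{j+1}-v_j)^2 .
\]
Its kernel $N$ consists of the constant tuples with $v_0=\dots=v_p$. For $v\in N$,
\[
\langle\mathcal T(u,\delta),v\rangle_{L^2}=\delta\sum_{j\ge p}(v_{j+1}-v_j)\int_Ce_j .
\]
Divide the $N$-component of $\mathcal T$ by $\delta$. The new $N$-component vanishes at $u=0$, by our normalization. Its derivative along $N$ is the positive definite form $\sum_{j\ge p}(v_{j+1}-v_j)^2$. The linearization of the modified map is therefore block triangular and invertible. By the implicit function theorem and elliptic regularity, there is a smooth solution for small $\delta>0$.

The connection $D_0+A-A^\dagger$ is unitary. So $\nabla_\zeta$ is the twistor line of a polystable nilpotent $\SL(q,\C)$-Higgs bundle, with holomorphic structure $D_0^{0,1}-A^\dagger$.

Choose integers $w_j$ with $w_j-w_{j+1}=q-p$ for $j<p$ and $w_j-w_{j+1}=-p$ for $j\ge p$. This is possible because these differences sum to zero. Conjugation by $\diag(s^{w_j})$ transforms $\nabla_{s^q}$ into
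\[
s^{-p}(\phi+A)+D_0+s^p(\phi^\dagger-A^\dagger).
\]
This is a WKB family. Its leading term is not nilpotent, since $a_{q-1}\cdots a_0\ne0$. By Proposition~\ref{prop:lower} the traces are not all constant, so the Higgs bundle is not a fixed point, and its exponent is $p/q$.

Assign exponent $0$ to fixed points. The exponent of a direct sum is then the largest exponent of a summand. To see this, apply Proposition~\ref{prop:lower} to the sum of the families given by Proposition~\ref{prop:secondary}, after a common base change. A summand of rank less than $q$ has an exponent with denominator less than $q$. So our Higgs bundle is stable. Adding trivial summands realizes $p/q$ in every rank $n\ge q$.
\end{proof}

\subsection{WKB curves for large denominators}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Proposition~\ref{prop:secondary} and $q>n/2$, we have $\det(\mu-\Phi)=\mu^{n-q}(\mu^q-b)$ for some $0\ne b\in H^0(C,K_C^q)$. Let $\theta=-\alpha\vartheta$ be the argument of $t$.

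We construct $\gamma$ as in \cite[Appendix A]{Sch22}. On the normalization of the curve $\mu^q=b$, the flow along which $e^{\ii\theta}\lambda$ takes the value $1$ preserves a finite area. So it has a recurrent orbit that avoids the points over the zeros of $b$. Close up a long segment of this orbit by a $C^1$-small modification inside a flow box. This gives a smooth loop on which $|\arg(e^{\ii\theta}\lambda)|<\pi/(2q)$. Let $\gamma$ be its projection to $C$.

Along $\gamma$, flat sections satisfy a periodic system $y'=s^{-p}A(x,s)y$, smooth in $x\in\R/\Z$ and holomorphic in $s$. In a suitable periodic frame $A(x,0)=\mu(x)\oplus A_0(x)$, where $\mu$ is scalar and the eigenvalues of $e^{\ii\theta}(A_0-\mu)$ have negative real part. Since $A_0-\mu$ is invertible, we can solve order by order for a periodic gauge transformation $1+\sum_{j=1}^ps^j\Xi_j(x)$ that makes the system block diagonal up to $O(s)$. Write its scalar block as $\sum_{j=0}^pm_j(x)s^{-j}$, so that $m_p=\mu$, and put $Z_j=\int_0^1m_j\,dx$.

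Subtract this scalar from the system. The second block becomes $t(A_0-\mu+O(s))$. Lyapunov's equation gives a smooth hermitian metric in which this has hermitian part at most $-c|t|$. So the forward evolution of the block diagonal system is uniformly bounded, and over one period it tends to the projector onto the first block. By Duhamel's formula, the remainder $O(s)$ does not change this limit. The expression in the theorem therefore tends to $e^{Z_0}\ne0$. Finally, $Z_p$ is the integral of $\lambda$ over our loop, so $Z_p\in\Gamma(\Phi)$ and $\Re(e^{\ii\theta}Z_p)>0$.
\end{proof}

\appendix
\section{Stokes data over an interval}\label{app:stokes}

For fixed $\theta$, the construction below is a variant of the canonical splitting of Stokes filtrations \cite{LR94,Boa19}. We need it over rings and with a parameter, so we give a full proof.

Let $O$ be a strict partial order on $\{1,\dots,r\}$ and let $\Pi$ be a decomposition over a commutative ring. The matrices $1+\sum_{(i,j)\in O}\Pi_iw\Pi_j$ form a unipotent group $U_O(\Pi)$. Write $\Pi\sim_O\Pi'$ if $\Pi'=u\Pi u^{-1}$ for some $u\in U_O(\Pi)$. In that case $U_O(\Pi')=U_O(\Pi)$, so this is an equivalence relation. Moreover $u=\sum_j\Pi_j'\Pi_j$ is unique. Hence two decompositions that are equivalent for both $O$ and $O'$ are equivalent for $O\cap O'$.

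We have $\Pi\sim_O\Pi'$ if and only if $\Pi_i\Pi'_j=\Pi'_i\Pi_j=0$ for all $i\neq j$ with $(i,j)\notin O$. The condition is clearly necessary. Conversely, it gives $\Pi_i\Pi'_j\Pi_i=0$ for $j\ne i$, so that $\sum_j\Pi_j'\Pi_j$ lies in $U_O(\Pi)$.

The relation $\prec_\omega$ of \eqref{eq:order} is a strict partial order. Indeed, if $i\prec j\prec l$, then the leading term of $\Lambda_{il}$ is that of $\Lambda_{ij}$, that of $\Lambda_{jl}$, or their sum. Also $i\prec_\omega j$ is an open condition on $\omega$.

Let $\cQ$ be a sheaf of commutative rings on $I$. A \emph{Stokes datum} over $\cQ$ assigns to each $\omega=(\theta,\psi)\in I\times S^1$ an equivalence class $\cC_\omega$, for $\prec_\omega$, of decompositions over $\cQ_\theta$. We require that each member of $\cC_\omega$ also belong to $\cC_{\omega'}$ for all $\omega'$ near $\omega$.

\begin{prop}\label{prop:stokes}
Every class $\cC_\omega$ contains a decomposition whose entries are germs of global sections of $\cQ$.
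\end{prop}

\begin{proof}
First fix $\theta$ and regard $\psi$ as a real number. Call $\psi$ \emph{critical} if $\prec_\psi$ is not a total order. Critical directions are isolated, and $\cC_\psi$ is constant between them.

For non-critical $\psi$ and $\psi'>\psi$, let $O(\psi,\psi')$ be the set of pairs $i\prec_\psi j$ for which $i\prec j$ fails somewhere on $[\psi,\psi']$. This set is transitive. Indeed, let $(i,j)$ and $(j,l)$ belong to it. If $a_{ij}\ne a_{jl}$, then $\Lambda_{il}$ has the same leading term as $\Lambda_{ij}$ or $\Lambda_{jl}$. If $a_{ij}=a_{jl}$, consider the later of the two directions at which these pairs first fail. There both real parts in \eqref{eq:order} are non-negative, and so $i\prec l$ fails as well.

\emph{Crossing one critical direction.} Let $\psi_*$ be the first critical direction after $\psi$, and put $O=O(\psi,\psi_*)$. Then $\prec_\psi$ is the disjoint union of $\prec_{\psi_*}$ and $O$. We claim that each $\Pi\in\cC_\psi$ is $O$-equivalent to a unique $\Pi^+\in\cC_{\psi_*}$. Uniqueness holds because the two orders are disjoint.

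For existence, choose $\Pi^*\in\cC_{\psi_*}$ and write $\Pi=u\Pi^*u^{-1}$ with $u\in U_{\prec_\psi}(\Pi^*)$. By induction on the distance from the diagonal, factor $u=u_*u_O$ with $u_*\in U_{\prec_{\psi_*}}(\Pi^*)$ and $u_O\in U_O(\Pi^*)$. Then take $\Pi^+=u_*\Pi^*u_*^{-1}$. Its entries lie in the ring generated by those of $\Pi$ and $\Pi^*$.

\emph{Sweeping.} Repeating this step defines a \emph{sweep} $\cC_\psi\to\cC_{\psi'}$ for non-critical $\psi<\psi'$. It fixes any decomposition that belongs to all the intermediate classes. We claim that
\begin{equation}\label{eq:forget}
\text{$O(\psi,\psi')$-equivalent members of $\cC_\psi$ have the same image in $\cC_{\psi'}$.}
\end{equation}
If there is no critical direction in between, then $O(\psi,\psi')$ is empty and there is nothing to prove. Otherwise $O\subset O(\psi,\psi')$. So after the first crossing the two decompositions are equivalent both for $O(\psi,\psi')$ and for $\prec_{\psi_*}$. The intersection of these orders is contained in $O(\psi_+,\psi')$ for $\psi_+$ slightly larger than $\psi_*$. The claim follows by induction.

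If $\psi'>\psi+\pi$, then $O(\psi,\psi')$ is all of $\prec_\psi$, so the sweep is constant. This singles out a \emph{canonical} decomposition on each interval between consecutive critical directions. It also belongs to the class at the left endpoint. By periodicity there are only finitely many canonical decompositions. Let $B_\theta\subset\cQ_\theta$ be the ring generated by their entries. By the construction of $\Pi^+$, it is the smallest subring over which every class $\cC_{(\theta,\psi)}$ has a member.

\emph{Varying $\theta$.} Let $\psi_l$ be the critical directions at $\theta$, in increasing order. Let $\Pi^l$ be the canonical decomposition on $(\psi_l,\psi_{l+1})$, extended to a section near $\theta$. Fix a small $\epsilon>0$. For all $\theta'$ close to $\theta$ the following hold.
\begin{itemize}
\item $\Pi^l\in\cC_{(\theta',\psi)}$ for $\psi_l-\epsilon\le\psi\le\psi_{l+1}-\epsilon$.
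\item The order $O(\psi_l-\epsilon,\psi_l+\epsilon)$ is the same at $\theta'$ as at $\theta$, and $\Pi^{l-1}$ and $\Pi^l$ are equivalent for it.
\end{itemize}
By \eqref{eq:forget}, the sweep at $\theta'$ from $\psi_l-\epsilon$ to $\psi_{l+1}-\epsilon$ takes $\Pi^{l-1}$ to $\Pi^l$. So the $\Pi^l$ are among the canonical decompositions at $\theta'$. They also represent all classes at $\theta'$. Their entries therefore generate $B_{\theta'}$.

Thus $I$ is covered by finitely many open intervals, on each of which the rings $B_\theta$ are generated by a fixed finite set of sections of $\cQ$. An element of $B_\theta$ extends over any such interval containing $\theta$, as a polynomial in these sections. At a point $\theta'$ of the overlap with the next interval its germ lies in $B_{\theta'}$, so it can be continued from there in the same way. Continuing to both ends of $I$ gives a global section of $\cQ$.
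\end{proof}

\end{document}
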